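\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Remark}{\medskip\noindent\textbf{Remark.} }
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}

\title{Wave attractors and the rigidity of ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Linear waves in a rotating stratified fluid filling an ellipsoid have a complete set of polynomial modes. We prove converse statements for smooth containers of positive curvature. Every planar container other than an ellipse has absolutely continuous spectrum for an open dense set of directions of gravity. Every three dimensional container other than an ellipsoid carries, for an open set of rotation vectors, a smooth wave with unbounded $H^1$ norm. The waves are constructed at radial sinks. To find the sinks we prove Tabachnikov's conjecture that ellipses are the only ovals all of whose chess billiard maps are conjugate to rotations.
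\end{abstract}

\maketitle

\section{Introduction}

Waves in a rotating or stratified fluid behave in two very different ways, depending on the shape of the container. In an ellipse or an ellipsoid they are superpositions of polynomial normal modes. In many other containers rays converge to closed polygons, the wave attractors of Maas--Lam \cite{ML}, and energy moves to ever smaller scales. Colin de Verdi\`ere and Saint-Raymond \cite{CS} modelled the second behaviour by pseudodifferential operators of order zero, and Dyatlov and Zworski \cite{DZ} analysed it by treating attractors as radial sinks.

Here we address the inverse question: are ellipsoids the only containers of the first kind? We show that they are, if the good behaviour is required to persist as gravity or rotation is varied.

The analytic idea comes from \cite[\S\S3.1--3.2]{DZ}. At a radial sink the stationary equation can be solved below a threshold regularity, and the singularity of the solution is detected by the flux $\Im\langle (P-\lambda)u,u\rangle$. We use this locally. One sink produces a solution with nonzero flux, whatever the other rays do, and that solution forces a cascade. The geometric part of the paper shows that only ellipsoids can avoid sinks.

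Completeness of modes in ellipses goes back to Aleksandrjan \cite{Al}; see also Colin de Verdi\`ere--Li \cite{CL}. For ellipsoids we refer to Lebovitz \cite{Le}, Backus--Rieutord \cite{BR}, Ivers \cite{Iv} and Colin de Verdi\`ere--Vidal \cite{CV}, and to Vidal--Colin de Verdi\`ere \cite{VC} when stratification is present. In the plane, continuous spectrum was related to ray dynamics in \cite{Al} and by Ralston \cite{Ra}. Dyatlov--Wang--Zworski \cite{DWZ} proved a limiting absorption principle under a Morse--Smale assumption, and J\'ez\'equel--Wang \cite{JW} have since included viscosity. These results start from an attractor, and do not decide which containers have one. The closest rigidity theorem known to us is that of Tabachnikov \cite{Ta}, who treated the ray dynamics in centrally symmetric ovals.

\subsection{The main results}

By a \emph{container} we mean a bounded convex open set $\Omega\subset\RR^d$, $d=2,3$, whose boundary is $C^\infty$ and has positive curvature. Let $\nu$ be its outward normal. The linearized Boussinesq equations for the velocity $u$, buoyancy $\varrho$ and pressure $p$ are
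\begin{equation}\label{eq:bous}
\begin{gathered}
\partial_tu+f\times u-\varrho N+\nabla p=0,\qquad \partial_t\varrho+N\cdot u=0,\\
\dv u=0,\qquad \nu\cdot u|_{\partial\Omega}=0 .
\end{gathered}
\end{equation}
The constant vector $N\neq0$ points against gravity and its length is the buoyancy frequency. The constant vector $f$ is twice the angular velocity. For $d=2$ we take $f=0$ and $|N|=1$. In \S\ref{s:op} we write \eqref{eq:bous} as $i\partial_tU=PU$, where $U=(u,\varrho)$ and $P$ is bounded and self-adjoint.

If $\Omega$ is an ellipse or an ellipsoid then, for all $N$ and $f$, the spectrum of $P$ is pure point and smooth solutions are bounded in every Sobolev space (see \S\ref{s:ex}). Our first two results are converses.

\begin{theo}\label{t:2}
Let $\Omega\subset\RR^2$ be a container which is not an ellipse. There is a closed nowhere dense set $\mathcal E\subset\mathbb S^1$, finite if $\partial\Omega$ is real analytic, such that for every $N\in\mathbb S^1\setminus\mathcal E$ the absolutely continuous spectrum of $P$ contains an interval. For these $N$ there is also a solution of \eqref{eq:bous} with
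\begin{equation}\label{eq:grow}
U\in C^\infty(\RR\times\overline\Omega),\qquad \limsup_{t\to+\infty}\|U(t)\|_{H^1(\Omega)}=\infty .
\end{equation}
\end{theo}

Thus ellipses are the only planar containers whose normal modes remain complete under all small tilts.

\begin{theo}\label{t:3}
Let $\Omega\subset\RR^3$ be a container which is not an ellipsoid, and fix $N\neq0$. For all $f$ in a nonempty open subset of $\RR^3$ there is a solution of \eqref{eq:bous} satisfying \eqref{eq:grow}.
\end{theo}

For a direction $a$, let $\gamma_a:\partial\Omega\to\partial\Omega$ exchange the ends of each chord parallel to $a$. In the plane, $\gamma_b\gamma_a$ is the \emph{chess billiard map}, studied already by John \cite{Jo}. For an ellipse it is conjugate to a rotation for every pair $a,b$. Tabachnikov \cite{Ta} conjectured that no other oval has this property; see also the problem list \cite{OP}. We prove a stronger statement, which involves only the rotation number $\frac12$ and an arbitrarily small set of directions.

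\begin{theo}\label{t:g}
Let $\Omega\subset\RR^2$ be a container. Suppose that for each direction $a$ in a nonempty open set there is a direction $b\neq a$ with $(\gamma_b\gamma_a)^2=\mathrm{id}$. Then $\Omega$ is an ellipse. In particular, $\Omega$ is an ellipse if all the maps $\gamma_b\gamma_a$ are topologically conjugate to rotations.
\end{theo}

We do not decide whether a container other than an ellipse can have pure point spectrum for one of the exceptional directions $N\in\mathcal E$. In dimension three we prove growth of Sobolev norms but not the presence of continuous spectrum, and the argument does not cover $N=0$.

\subsection{The operator $P$}\label{s:op}

We work in $L^2(\Omega;\CC^d\times\CC)$, with the inner product linear in the first argument, and abbreviate $(\nabla q,0)$ to $\nabla q$. Let $\cH$ be the orthogonal complement of $\{\nabla q:q\in H^1(\Omega)\}$ and let $\Pi$ be the orthogonal projection onto $\cH$. We put
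\[
\cA(u,\varrho):=i(\varrho N-f\times u,\,-N\cdot u),\qquad P:=\Pi\cA|_{\cH}.
\]
The matrix $\cA$ is Hermitian, so $P$ is bounded and self-adjoint. Write $\|\cdot\|_k$ for the $H^k$ norm and $\cH^k:=\cH\cap H^k$. By elliptic regularity for the Neumann problem, $\Pi$ is bounded on $H^k$ for integers $k\geq0$. Hence $P$ is bounded on $\cH^k$, and $e^{-itP}F$ is a smooth solution of \eqref{eq:bous} for each $F\in\cH^\infty$.

\subsection{Examples}\label{s:ex}

We first recall the argument for ellipsoids, following \cite{Le,BR}. Let $\Omega=\{\rho>0\}$ with $\rho$ quadratic. Suppose that a polynomial vector field $u$ of degree at most $n$ is orthogonal to $\nabla q$ for all polynomials $q$ of degree at most $n+1$. Taking $q=\rho\dv u$ gives $\dv u=0$, and then $q=u\cdot\nabla\rho$ gives $\nu\cdot u=0$. It follows that $\Pi$ preserves polynomials of degree at most $n$.

The polynomials of degree at most $n$ in $\cH$ therefore form finite dimensional $P$-invariant spaces $\cH_n$ with dense union, and the spectrum is pure point. The components of a smooth solution in $\cH_n\ominus\cH_{n-1}$ have norms which are $\mathcal O(n^{-\infty})$ and independent of time. Markov's inequality then bounds all Sobolev norms uniformly in time.

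Next, if an oval is symmetric about two perpendicular axes $a,b$, then $(\gamma_b\gamma_a)^2=\mathrm{id}$. So Theorem \ref{t:g} fails for a single direction.

Finally, linearization at the disc does not prove Theorem \ref{t:g}. If the support function is $1+\epsilon h_1$ with $h_1(\theta+\pi)=-h_1(\theta)$, then the hypothesis, in the form \eqref{eq:pon} below, holds for all directions up to $\mathcal O(\epsilon^2)$. This is the difficulty which is absent under central symmetry.

\section{Geometry of inscribed parallelograms}\label{s:geo}

In this section $\Omega$ is a planar container. Put $e_\theta=(\cos\theta,\sin\theta)$ and $t_\theta=(-\sin\theta,\cos\theta)$. Let $h(\theta)$ be the support function, $x(\theta)=he_\theta+h't_\theta$ the boundary point with normal $e_\theta$, and $\kappa=(h+h'')^{-1}$ the curvature there.

\subsection{Hyperbolic parallelograms and Poncelet pairs}

Let $a\neq b$ be two directions. The vertices of a nondegenerate inscribed parallelogram with sides parallel to $a$ and $b$ are fixed by $\beta:=(\gamma_b\gamma_a)^2$. Both $\gamma_a$ and $\gamma_b$ conjugate $\beta$ to $\beta^{-1}$, so the derivatives of $\beta$ at adjacent vertices are reciprocal positive numbers. We call the parallelogram \emph{hyperbolic} if they differ from $1$. Such a parallelogram persists under small changes of $a$, $b$ and $\Omega$. We call $(a,b)$ a \emph{Poncelet pair} if $\beta=\mathrm{id}$.

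\begin{lemm}\label{l:dich}
Let $\theta_1,\theta_2$ be affine functions of $s\in[0,1]$ with $\theta_1'\leq0\leq\theta_2'$ and $\theta_2-\theta_1=\pi s$. Then for some $s\in(0,1)$ the pair $(t_{\theta_1(s)},t_{\theta_2(s)})$ either is a Poncelet pair or has a hyperbolic parallelogram.
\end{lemm}

\begin{proof}
The vector $(x(\psi)-x(\phi))/\sin\frac{\psi-\phi}2$ extends to a smooth nonvanishing function on $\RR^2$. It is a positive multiple of $t_{\Theta(\phi,\psi)}$, where $\Theta$ is smooth, $\Theta(\phi,\phi)=\phi$, and $\Theta(\phi,\psi+2\pi)=\Theta(\phi,\psi)+\pi$. Both partial derivatives of $\Theta$ are positive: chords are transversal to $\partial\Omega$, and on the diagonal the derivatives equal $\frac12$.

The equation $\Theta(\phi,\tilde\gamma_\theta(\phi))=\theta$ therefore defines a smooth lift of $\gamma_{t_\theta}$ with
\[
\partial_\phi\tilde\gamma_\theta<0,\qquad \partial_\theta\tilde\gamma_\theta>0,\qquad \tilde\gamma_{\theta+\pi}=\tilde\gamma_\theta+2\pi .
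\]
For $\beta_s:=(\tilde\gamma_{\theta_2}\tilde\gamma_{\theta_1})^2$ we get $\partial_s\beta_s>0$, $\beta_0(\phi)=\phi$ and $\beta_1(\phi)=\phi+4\pi$. Hence $\beta_s(\phi)=\phi+2\pi$ has a unique solution $s(\phi)\in(0,1)$, and it is smooth in $\phi$.

If $s(\phi)$ is constant we have a Poncelet pair. If $s'(\phi)\neq0$, then $x(\phi)$ is a fixed point of $\beta$ with derivative different from $1$. None of the four vertices of the corresponding closed polygon is fixed by $\gamma_a$ or $\gamma_b$, since at such a vertex the derivative of $\beta$ would equal its reciprocal. So the polygon is a nondegenerate parallelogram.
\end{proof}

Let $\cP$ be the set of $\theta$ for which $t_\theta$ belongs to a Poncelet pair. To describe it we use the width and the affine diameter,
\[
w(\theta):=h(\theta)+h(\theta+\pi),\qquad D(\theta):=x(\theta)-x(\theta+\pi)=we_\theta+w't_\theta .
\]
Since $\det(D,D')=w(w+w'')>0$, the condition $t_{\theta^*}\parallel D(\theta)$ defines an increasing diffeomorphism $\theta\mapsto\theta^*$ of $\RR/\pi\mathbb Z$.

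Let $L(\theta)$ be the length of the longest chord parallel to $t_\theta$. For $0<\ell<L(\theta)$ exactly two chords parallel to $t_\theta$ have length $\ell$, and they span an inscribed parallelogram. Let $M(\theta,\ell)$ be the midpoint of the chord on the side of $x(\theta)$. The other side of the parallelogram is
\[
D(\theta,\ell):=M(\theta,\ell)-M(\theta+\pi,\ell)=:D_1e_\theta+D_2t_\theta ,
\]
which tends to $D(\theta)$ as $\ell\to0$.

\begin{lemm}\label{l:cov}
We have
\begin{equation}\label{eq:cov}
\partial_\theta D_1=\partial_\ell(\ell D_2).
\end{equation}
Moreover, $\theta\in\cP$ if and only if
\begin{equation}\label{eq:pon}
w(\theta)D_2(\theta,\ell)=w'(\theta)D_1(\theta,\ell),\qquad 0<\ell<L(\theta).
\end{equation}
In that case the Poncelet pair is $(t_\theta,t_{\theta^*})$, so that $\theta^*\in\cP$ and $\theta^{**}=\theta$ modulo $\pi$.
\end{lemm}

\begin{proof}
Write $M=M_1e_\theta+M_2t_\theta$. The area of the cap $\Omega\cap\{x\cdot e_\theta>M_1\}$ has differential $\ell(M_2\,d\theta-dM_1)$. This form is closed, so $\partial_\theta M_1=\partial_\ell(\ell M_2)$. Adding the same identity at $\theta+\pi$ gives \eqref{eq:cov}.

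If $(t_\theta,b)$ is a Poncelet pair, then $\gamma_b$ commutes with $\gamma_{t_\theta}$. It therefore moves each chord parallel to $t_\theta$ to a translate of itself in the direction $b$, and it fixes at most one of these chords. Thus $D(\theta,\ell)\parallel b$ for all $\ell$. Letting $\ell\to0$ gives $b\parallel D(\theta)$ and \eqref{eq:pon}. Conversely, \eqref{eq:pon} says that the map $\beta$ of the pair $(t_\theta,t_{\theta^*})$ fixes the vertices of all these parallelograms, and they are dense in $\partial\Omega$.
\end{proof}

\Remark Up to a rotation by a right angle, $D(\theta,\ell)$ is the gradient at $v=\ell t_\theta$ of the covariogram $|\Omega\cap(\Omega+v)|$. This is a standard fact, see \cite{AB}, and \eqref{eq:cov} is a form of it. Condition \eqref{eq:pon} for all $\theta$ says that the level curves of the covariogram are homothetic. For centrally symmetric bodies that property was shown to characterize ellipsoids by Meyer--Reisner--Schmuckenschl\"ager \cite{MRS}. Triangles have it too, so some regularity is needed in general.

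\subsection{Intervals of Poncelet directions}

We now assume that $\cP$ contains an open interval $I$. Introduce a parameter $\tau$ by $d\tau=d\theta/w^2$, denote $\tau$-derivatives by dots, and put
\[
\kappa_0:=w^3(w+w''),\qquad m(\theta):=\frac{\kappa(\theta)-\kappa(\theta+\pi)}{\kappa(\theta)+\kappa(\theta+\pi)}\in(-1,1).
\]
Thin parallelograms give a differential equation for $m$.

\begin{lemm}\label{l:ode}
There are constants $C_1>0$ and $C_2$ such that, on $I$,
\begin{gather}
\kappa(\theta)+\kappa(\theta+\pi)=C_1w^3,\qquad \kappa_0=\frac4{C_1(1-m^2)},\label{eq:first}\\
3m\ddot m-\dot m^2+\frac{72}{C_1(1-m^2)}=C_2 .\label{eq:second}
\end{gather}
\end{lemm}

\begin{proof}
By \eqref{eq:cov} and \eqref{eq:pon}, the function $\ell D_1$ is annihilated by $\partial_\theta-(w'/w)\ell\partial_\ell$. Hence
\begin{equation}\label{eq:homo}
D_1/w\ \text{ is a function of $\ell w$ alone, for $\theta\in I$ and small $\ell$.}
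\end{equation}

Near $x(\theta)$ write the boundary as a graph $\frac\kappa2(s^2+c_3s^3+c_4s^4+\cdots)$ over its tangent line. With primes denoting $\theta$-derivatives,
\[
c_3=\tfrac13\kappa',\qquad c_4=\tfrac1{12}(\kappa'^2+\kappa\kappa'')+\tfrac14\kappa^2 .
\]
Inverting the series shows that the chord of length $\ell$ lies at distance
\[
\tfrac\kappa2\big((\ell/2)^2+(c_4-\tfrac54c_3^2)(\ell/2)^4\big)+\mathcal O(\ell^5)
\]
from the tangent. For $k:=\kappa^{1/3}$ we have $c_4-\frac54c_3^2=\frac14k^5(k+k'')$. With $k_+(\theta)=k(\theta)$ and $k_-(\theta)=k(\theta+\pi)$ we obtain
\[
D_1=w-\frac{\ell^2}8\sum_\pm k_\pm^3-\frac{\ell^4}{128}\sum_\pm k_\pm^8(k_\pm+k_\pm'')+\mathcal O(\ell^5).
\]

Put $k_\pm=wK_\pm$. Then $k_\pm+k_\pm''=w^{-3}(\ddot K_\pm+\kappa_0K_\pm)$, so \eqref{eq:homo} shows that
\[
C_1:=\sum_\pm K_\pm^3\qquad\text{and}\qquad \sum_\pm\big(K_\pm^8\ddot K_\pm+\kappa_0K_\pm^9\big)
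\]
are constant on $I$. Thus $K_\pm^3=C_1(1\pm m)/2$. Since $w+w''=k_+^{-3}+k_-^{-3}$, we also have $\kappa_0=K_+^{-3}+K_-^{-3}$. This proves \eqref{eq:first}. Substitution gives
\[
\sum_\pm K_\pm^8\ddot K_\pm=\frac{C_1^3}{18}(3m\ddot m-\dot m^2),\qquad
\kappa_0\sum_\pm K_\pm^9=C_1^2\Big(\frac4{1-m^2}-3\Big),
\]
and \eqref{eq:second} follows.
\end{proof}

Equation \eqref{eq:second} has many nonconstant solutions. We exclude them by comparing with the parallelograms which are thin in the other direction.

\begin{lemm}\label{l:const}
The function $m$ is constant on $I$, and $w$ agrees on $I$ with the support function of an ellipse centred at $0$.
\end{lemm}

\begin{proof}
The curve $n:=e_\theta/w$ satisfies
\begin{equation}\label{eq:hill}
\dot n=wt_\theta-w'e_\theta\perp D(\theta),\qquad \det(n,\dot n)=1,\qquad \ddot n=-\kappa_0n .
\end{equation}
A star will denote evaluation at $\theta^*$. Since $t_{\theta^*}\parallel D(\theta)$, we have $n^*=r\dot n$ for a nonvanishing function $r$. By Lemma \ref{l:cov}, $t_\theta\parallel D(\theta^*)$ for $\theta\in I$, so $dn^*/d\tau=\dot r\dot n-r\kappa_0n$ is parallel to $n$. Hence $r$ is constant and
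\[
\frac{d\tau^*}{d\tau}=\det\Big(n^*,\frac{dn^*}{d\tau}\Big)=r^2\kappa_0 .
\]
The interval $I^*$ also lies in $\cP$, so $d\tau/d\tau^*$ is in the same way a constant multiple of $\kappa_0^*$. Put $z:=1-m^2$. Applying \eqref{eq:first} on $I$ and on $I^*$, we find positive constants $z_0,c_0$ with
\begin{equation}\label{eq:dual}
zz^*=z_0,\qquad d\tau^*/d\tau=c_0/z .
\end{equation}

Suppose that $m$ is not constant, and pass to a subinterval on which $\dot z\neq0$. There $z$ and $z^*$ are coordinates with values in $(0,1)$, and we can write $\dot m^2=G(z)$ and $(dm^*/d\tau^*)^2=G_*(z^*)$. As $\ddot m=-mG'(z)$, equation \eqref{eq:second} becomes
\begin{equation}\label{eq:lin}
\frac d{dz}\Big((1-z)^{-1/3}G(z)\Big)=\tfrac13(1-z)^{-4/3}\Big(\frac{72}{C_1z}-C_2\Big).
\end{equation}
The function $G_*$ solves the same equation with possibly different constants. Differentiating $zz^*=z_0$, squaring, and using \eqref{eq:dual} and $\dot z^2=4(1-z)G(z)$, we get
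\begin{equation}\label{eq:match}
(1-z)\,G(z)=c_0^2\,\frac{1-z^*}{(z^*)^2}\,G_*(z^*),\qquad z^*=z_0/z .
\end{equation}

By \eqref{eq:lin}, $G$ continues holomorphically to the upper half-plane and $G_*$ to the lower one. So \eqref{eq:match} holds for $\Im z>0$. Let $z\to0$ along the imaginary axis. The right side of \eqref{eq:lin} has a nonzero residue at $0$, so $|G(z)|\to\infty$. It is integrable at infinity, so $G_*(z^*)=\mathcal O(|z^*|^{1/3})$, and the right side of \eqref{eq:match} tends to $0$. This contradiction shows that $m$ is constant.

Now $\kappa_0$ is a positive constant, and by \eqref{eq:hill} there is a positive definite quadratic form $Q$ with $Q(n)=1$. That is, $w^2=Q(e_\theta)$ on $I$.
\end{proof}

It remains to pass from arcs to the whole boundary.

\begin{lemm}\label{l:ell}
If $\cP$ contains an open interval, then $\Omega$ is an ellipse.
\end{lemm}

\begin{proof}
The hypothesis is invariant under linear maps, and $w$ is the support function of $\Omega-\Omega$. By Lemma \ref{l:const} we may therefore assume that $w$ is constant on $I$. Then \eqref{eq:pon} and \eqref{eq:cov} give $D_2=0$ and $\partial_\theta D_1=0$. So for $\theta\in I$ our parallelograms are rectangles, and for fixed $\ell$ the rectangle moves rigidly as $\theta$ varies.

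By \eqref{eq:first} and Lemma \ref{l:const}, $\kappa$ is constant on $I$ and on $I+\pi$. Thus $x(\theta)=x_++r_+e_\theta$ and $x(\theta+\pi)=x_--r_-e_\theta$ on $I$, with $r_\pm>0$. Since $D(\theta)\parallel e_\theta$ on $I$, the centres $x_\pm$ coincide, and we place them at the origin. Let $\Gamma\subset\partial\Omega$ be the open set on which $|x|$ is locally constant. Let $\Gamma_+$ and $\Gamma_-$ be its components containing $x(I)$ and $x(I+\pi)$.

Suppose that two vertices of one of the rectangles lie in $\Gamma$. As $\theta$ varies slightly with $\ell$ fixed, their distances to the origin stay constant. By continuity the origin is then at rest in the frame of the rectangle, so the rectangle rotates about the origin. Consequently every vertex different from $0$ lies in $\Gamma$.

Choose $\theta\in I$ so that $t_\theta$ is not parallel to any chord joining two endpoints of the arcs $\Gamma_\pm$. For small $\ell$ all four vertices lie in $\Gamma_+\cup\Gamma_-$. Suppose that this fails for the first time at some $\ell_0<L(\theta)$. At $\ell_0$ the vertices lie in the closures of $\Gamma_\pm$, so none is $0$, and at least one is outside $\Gamma$. By the previous paragraph at least three are outside $\Gamma$, and these are endpoints of $\Gamma_\pm$. Two of them span a side parallel to $t_\theta$, contrary to the choice of $\theta$.

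Hence $|x|$ is constant on each of the four arcs traced by the vertices for $0<\ell<L(\theta)$. The closures of these arcs cover $\partial\Omega$, which is therefore a circle.
\end{proof}

\section{Outgoing waves at a radial sink}\label{s:sink}

We return to $d=2,3$ and use the following frequencies and vectors:
\begin{equation}\label{eq:ab}
\begin{aligned}
d=2:&\quad 0<\lambda<1, && a,b=\lambda N\pm\sqrt{1-\lambda^2}\,N^\perp;\\
d=3:&\quad \lambda=|N|,\ \ f\times N\neq0, && a,b=N\pm f .
\end{aligned}
\end{equation}
Throughout \S\S\ref{s:sink}--\ref{s:flux} we assume that
\begin{equation}\label{eq:ass}
\begin{gathered}
\text{some section of $\Omega$ by a plane parallel to $a$ and $b$}\\
\text{has a hyperbolic parallelogram with sides parallel to $a$ and $b$.}
\end{gathered}
\end{equation}
For $d=2$ the section is $\Omega$ itself.

\subsection{The equation for the pressure}

The point of the choice $\lambda=|N|$ is that the three dimensional equation factors at this frequency.

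\begin{lemm}\label{l:alg}
Under \eqref{eq:ab} the matrix $\cA-\lambda$ is invertible. The velocity component of $(\cA-\lambda)^{-1}(\zeta,0)$ is $H\zeta$, where
\[
H=\tfrac c2(ab^T+ba^T)+iW,
\]
$c>0$, and $W$ is real and antisymmetric. For $d=2$ we have $W=0$.
\end{lemm}

\begin{proof}
Eliminating $\varrho$, we have to invert the matrix $u\mapsto\lambda^{-1}(N\cdot u)N-\lambda u-if\times u$. For $d=2$ its inverse is
\[
\frac{\lambda^2NN^T-(1-\lambda^2)N^\perp(N^\perp)^T}{\lambda(1-\lambda^2)} .
\]
For $d=3$ take $N=(0,0,\lambda)$ and $f=(f_1,0,f_3)$, with $f_1\neq0$. Then
\[
H=\begin{pmatrix}-\lambda&if_3&0\\-if_3&-\lambda&if_1\\0&-if_1&0\end{pmatrix}^{-1}
=\frac1{\lambda f_1^2}\begin{pmatrix}-f_1^2&0&-f_1f_3\\0&0&i\lambda f_1\\-f_1f_3&-i\lambda f_1&\lambda^2-f_3^2\end{pmatrix}.
\]
The real part of the last matrix is $NN^T-ff^T=\frac12(ab^T+ba^T)$.
\end{proof}

It follows that $\dv H\nabla=c\,\partial_a\partial_b$. Put $\cB p:=\nu\cdot H\nabla p|_{\partial\Omega}$, and define real vector fields tangent to $\partial\Omega$ by
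\[
X:=\tfrac c2\big((\nu\cdot a)b-(\nu\cdot b)a\big),\qquad Y:=W^T\nu .
\]
Then
\begin{equation}\label{eq:B}
\cB p=(X+iY)p\quad\text{if }\partial_ap=0,\qquad \cB p=(-X+iY)p\quad\text{if }\partial_bp=0 .
\end{equation}

\subsection{Sink structure}

We write the formulas for $d=3$. For $d=2$ the variables $y$ and $\eta$ are omitted.

Let $y$ be a nonconstant affine function vanishing on the plane in \eqref{eq:ass}. It is preserved by $\gamma_a$ and $\gamma_b$. Denote the vertices by $x_0$, $x_1=\gamma_ax_0$, $x_2=\gamma_bx_1$, $x_3=\gamma_ax_2$, with indices modulo $4$. Exchanging $a$ and $b$ if necessary, we may assume that the derivative $\mu$ of $(\gamma_b\gamma_a)^2$ along the section at $x_0$ is less than $1$. Put
\[
(\gamma,Z):=(\gamma_a,X)\ \text{ near }x_0,x_2,\qquad (\gamma,Z):=(\gamma_b,-X)\ \text{ near }x_1,x_3 .
\]

By the implicit function theorem there are coordinates $(\sigma,y)$ on $\partial\Omega$ near $x_0$ in which the fixed points of $\gamma^4$ are given by $\sigma=0$. Define $\sigma$ near $x_1,x_2,x_3$ successively by $\sigma\circ\gamma=\mu^{1/4}\sigma$. Near each of the four vertices we then have
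\[
\gamma(\sigma,y)=(\sigma'(\sigma,y),y),\qquad \sigma'(0,y)=0,\qquad \partial_\sigma\sigma'(0,0)=\mu^{1/4},
\]
and $Z$ is a nonvanishing multiple of $\partial_\sigma$.

Let $(\xi,\eta)$ be the dual variables. The lift of $\gamma$ to the cotangent bundle acts by
\[
\xi'=\xi/\partial_\sigma\sigma',\qquad \eta'/\xi'=(\partial_\sigma\sigma')\,\eta/\xi-\partial_y\sigma',
\]
where $\partial_y\sigma'=\mathcal O(\sigma)$. Fix $\mu^{1/4}<\alpha<\alpha_1<1$. Let $O_j=\{|\sigma|<\delta,\ |y|<\delta\}$ be the box around $x_j$, and $O=\bigcup_j O_j$. For small $\delta$ the boxes have disjoint closures, $\gamma(O_j)\subset O_{j+1}$, and on $O$
\begin{equation}\label{eq:sink}
0<\partial_\sigma\sigma'\leq\alpha,\qquad |\eta|\leq|\xi|\ \Longrightarrow\ |\eta'|\leq\alpha|\xi'| .
\end{equation}
Thus the conormal bundle of $\{\sigma=0\}$ attracts nearby covectors while their length grows. It is a radial sink in discrete time, and corresponds to the attracting Lagrangian of \cite{DZ}.

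Let $\gamma_*v:=v\circ\gamma^{-1}$, extended by zero. Scaling in $\sigma$ shows that the threshold regularity for $\gamma_*$ is $H^{1/2}$. We need the sink estimate only in $L^2(d\sigma\,dy)$, which lies below the threshold:
\begin{equation}\label{eq:contr}
\|\gamma_*v\|_0\leq\alpha^{1/2}\|v\|_0 .
\end{equation}

For $v\in C_c^\infty(O_j)$ let $Ev\in C^\infty(\overline\Omega)$ be equal to $v(x)$ on the chord $[x,\gamma x]$, $x\in O_j$, and to zero elsewhere. Extend $E$ to $C_c^\infty(O)$ by linearity. The chords are transversal to $\partial\Omega$, so $\|Ev\|_k\leq C\|v\|_k$ for $k=0,1$. By \eqref{eq:B},
\begin{equation}\label{eq:E}
\begin{gathered}
\dv H\nabla Ev=0,\qquad Ev|_{\partial\Omega}=v+\gamma_*v,\\
\cB Ev=(Z+iY)v-(Z-iY)\gamma_*v .
\end{gathered}
\end{equation}

\subsection{A solution with nonzero flux}

\begin{lemm}\label{l:out}
There are $v_n\in C_c^\infty(O)$, $n\geq0$, with $\|v_n\|_0\leq C\alpha^{n/4}$, and $g\in C^\infty(\partial\Omega)$, such that $p_n:=E(v_0+\dots+v_{n-1})$ satisfies
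\begin{equation}\label{eq:out}
\cB p_n\to g\ \text{ in }H^{-1}(\partial\Omega),\qquad \lim_{n\to\infty}\Im\int_{\partial\Omega}g\,\overline{p_n}\,dS\neq0 .
\end{equation}
For $d=2$ we can take $v_0\in C_c^\infty(O_0)$ and $v_n=\gamma_*^nv_0$, and then $\cB p_n=g-Zv_n$.
\end{lemm}

\begin{proof}
Let $v_0:=\varphi e^{i\omega\sigma}$. Here $\varphi\not\equiv0$ is smooth, real and compactly supported in $O_0\cap\{\sigma>\alpha_1\delta,\ |y|<\delta/4\}$, and $\omega\geq1$ will be chosen at the end. For any choice of $v_1,v_2,\dots$, \eqref{eq:E} gives
\begin{equation}\label{eq:tel}
\begin{gathered}
\cB p_n=(Z+iY)(v_0-v_n)+\sum_{j<n}r_j,\\
r_j:=(Z+iY)v_{j+1}-(Z-iY)\gamma_*v_j .
\end{gathered}
\end{equation}
We will arrange that $v_n$ is supported in $\{|\sigma|\leq\alpha_1\delta,\ |y|\leq\delta/2\}$ for $n\geq1$ and that, uniformly in $\omega$,
\begin{equation}\label{eq:err}
\|v_n\|_0\leq C\alpha^{n/4},\qquad \sum_j\|r_j\|_k\leq C_k\quad\text{for all }k .
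\end{equation}
For $d=2$ we have $Y=0$, and $v_n=\gamma_*^nv_0$ does this with $r_j=0$.

For $d=3$ we use the pseudodifferential calculus \cite[\S18.1]{Ho}. The operators $Z\pm iY$ are elliptic where $\xi\neq0$, and the quotient of their symbols has modulus one. Composing $Z-iY$ with a microlocal parametrix of $Z+iY$ and with a cutoff, we obtain $R\in\Psi^0(\partial\Omega)$ such that:
\begin{itemize}
\item $\WF(R)\subset\{|\eta|\leq|\xi|\}$, and the principal symbol of $R$ has modulus at most one;
\item $Rv$ is always supported in a fixed compact subset of $O\cap\{|\sigma|\leq\alpha_1\delta\}$;
\item $S:=(Z+iY)R-(Z-iY)$ is smoothing microlocally near
\[
\mathcal C:=\{|\sigma|\leq\alpha\delta,\ |y|\leq\delta/2,\ |\eta|\leq\alpha|\xi|\}.
\]
\end{itemize}
The essential norm of $R$ on $L^2$ is at most one. Composing $R$ on the right with a high frequency cutoff changes it by a smoothing operator and keeps these properties. So we may assume that $\|R\|_{L^2\to L^2}\leq\alpha^{-1/4}$.

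There is no contraction in $y$, and in that variable we use slowly expanding cutoffs. Choose $\chi_n\in C_c^\infty((-\delta/2,\delta/2);[0,1])$ with
\[
\chi_0=1\text{ on }[-\tfrac\delta4,\tfrac\delta4],\qquad \chi_{n+1}=1\text{ near }\supp\chi_n,\qquad |\chi_n^{(k)}|\leq C_k(n+1)^{2k},
\]
and define
\[
v_{n+1}:=\chi_{n+1}(y)R\gamma_*v_n .
\]
The first bound in \eqref{eq:err} follows from \eqref{eq:contr}. Since $\chi_n$ commutes with $\gamma_*$, for $n\geq1$ we have
\[
r_n=\big(S\gamma_*\chi_nR-(Z+iY)(1-\chi_{n+1})R\chi_n\gamma_*R\big)\gamma_*v_{n-1}.
\]
By \eqref{eq:sink}, the lift of $\gamma$ maps $\WF(\chi_nR)$ into $\mathcal C$. Also, $1-\chi_{n+1}$ and $\chi_n$ have disjoint supports. Hence every term in the symbol expansions of both compositions vanishes. The remainders are controlled by finitely many derivatives of $\chi_n$ and $\chi_{n+1}$, so
\[
\|r_n\|_k\leq C_k(n+1)^{C_k}\alpha^{n/4}.
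\]

For $n=0$ we have $r_0=S\gamma_*v_0-(Z+iY)(1-\chi_1)R\chi_0\gamma_*v_0$. The differential of the phase of $\gamma_*v_0$ lies in $\mathcal C$ on the support of its amplitude, so the first term is $\mathcal O(\omega^{-\infty})$ in $C^\infty$. The second term is a fixed smoothing operator applied to $v_0$. This proves \eqref{eq:err}.

By \eqref{eq:tel} and \eqref{eq:err}, the first part of \eqref{eq:out} holds with the smooth function $g:=(Z+iY)v_0+\sum_jr_j$. The traces of $p_n$ converge in $L^2(\partial\Omega)$, are bounded there uniformly in $\omega$, and equal $v_0$ on $\supp\varphi$. Therefore
\[
\lim_{n\to\infty}\Im\int g\,\overline{p_n}\,dS
=\Im\int\overline{v_0}\,(Z+iY)v_0\,dS+\mathcal O(1)
=\omega\int(Z\sigma)\varphi^2\,dS+\mathcal O(1).
\]
As $Z\sigma$ does not vanish on $O_0$, this is nonzero for large $\omega$.
\end{proof}

\section{Consequences of a nonzero flux}\label{s:flux}

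We first turn Lemma \ref{l:out} into a statement about $P$. It provides a generalized solution of $(P-\lambda)U=F$ whose pairing with $F$ is not real.

\begin{lemm}\label{l:flux}
There are $F\in\cH^\infty$ and a bounded linear functional $\cU$ on $\cH^1$ with
\begin{equation}\label{eq:flux}
\cU\big((P-\lambda)\Phi\big)=\langle\Phi,F\rangle\quad\text{for all }\Phi\in\cH^1,\qquad \Im\cU(F)\neq0 .
\end{equation}
\end{lemm}

\begin{proof}
Put $V_n:=(\cA-\lambda)^{-1}\nabla p_n$. Its velocity component is divergence free with normal trace $\cB p_n$. In particular $\cB p_n$ and $g$ have mean zero. Let $q_n$ and $q$ be harmonic functions with Neumann data $\cB p_n$ and $g$. Then
\[
U_n:=\Pi V_n=V_n-\nabla q_n,\qquad (P-\lambda)U_n=-\Pi\cA\nabla q_n .
\]
We set $F:=-\Pi\cA\nabla q\in\cH^\infty$.

Let $\Phi\in H^1(\Omega;\CC^{d+1})$. Integration by parts gives
\begin{equation}\label{eq:ibp}
|\langle\Phi,\nabla p\rangle|\leq C\|\Phi\|_1\big(\|p\|_{L^2(\Omega)}+\|p\|_{L^2(\partial\Omega)}\big).
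\end{equation}
Hence $\cU(\Phi):=\lim\langle\Phi,V_n\rangle$ exists and is bounded on $H^1$. For $\Phi\in\cH^1$ it equals $\lim\langle\Phi,U_n\rangle$. Next, $(1-\Pi)\Phi=\nabla\psi$ with $\psi\in H^2(\Omega)$, so
\[
\langle\Phi,\nabla q_n\rangle=\int_{\partial\Omega}\psi\,\overline{\cB p_n}\,dS\longrightarrow\langle\Phi,\nabla q\rangle .
\]
Applying this to $\cA\Phi$ gives the first identity in \eqref{eq:flux}. Finally, $U_n$ is orthogonal to $\nabla q$, and thus
\[
\begin{aligned}
\cU(F)&=-\lim\big\langle(\cA-\lambda)\nabla q,\,V_n-\nabla q_n\big\rangle\\
&=-\lim\int_{\partial\Omega}g\,\overline{p_n}\,dS+\big\langle(\cA-\lambda)\nabla q,\nabla q\big\rangle .
\end{aligned}
\]
The last term is real, so \eqref{eq:out} finishes the proof.
\end{proof}

In both applications we split $F$, for $\epsilon>0$, as
\begin{equation}\label{eq:split}
\begin{gathered}
F=\Phi_\epsilon+(P-\lambda)\Psi_\epsilon,\\
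\Phi_\epsilon:=\frac{\epsilon^2}{(P-\lambda)^2+\epsilon^2}F,\qquad
\Psi_\epsilon:=\frac{P-\lambda}{(P-\lambda)^2+\epsilon^2}F .
\end{gathered}
\end{equation}
Note that $\langle\Psi_\epsilon,F\rangle$ is real.

\subsection{Growth of the $H^1$ norm}

\begin{lemm}\label{l:grow}
Under \eqref{eq:ab} and \eqref{eq:ass}, the solution $U(t)=e^{-itP}F$ satisfies \eqref{eq:grow}.
\end{lemm}

\begin{proof}
Suppose that $\|U(t)\|_1\leq C$ for $t\geq0$. The forward orbit is then precompact in $\cH$. By unitarity, $U(t_j)\to F$ in $\cH$ for some $t_j\to+\infty$. Thus $U(t)=\lim U(t+t_j)$, and the bound holds for all $t\in\RR$.

The formulas
\[
\Phi_\epsilon=\frac\epsilon2\int_\RR e^{it\lambda-\epsilon|t|}U(t)\,dt,\qquad
\Psi_\epsilon=\frac i2\int_\RR(\sgn t)\,e^{it\lambda-\epsilon|t|}U(t)\,dt
\]
show that $\Psi_\epsilon\in\cH^1$ and that $\Phi_\epsilon$ is bounded in $\cH^1$. As $\epsilon\to0$, $\Phi_\epsilon$ tends in $\cH$, and hence weakly in $\cH^1$, to the projection $F_0$ of $F$ onto $\ker(P-\lambda)$. By \eqref{eq:flux},
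\[
\|F_0\|_0^2=\langle F_0,F\rangle=\cU\big((P-\lambda)F_0\big)=0 .
\]
So $\cU(\Phi_\epsilon)\to0$, and \eqref{eq:split} gives $\cU(F)=\lim\langle\Psi_\epsilon,F\rangle\in\RR$. This contradicts \eqref{eq:flux}.
\end{proof}

\subsection{Absolutely continuous spectrum}

For $d=2$ the sink exists for an interval of frequencies, and the solution has exactly the threshold size. That allows an argument in the spirit of the subordinacy theory of Gilbert--Pearson \cite{GP}. At Morse--Smale frequencies the conclusion is known from \cite{DWZ}. We give a direct proof which needs only one parallelogram.

\begin{lemm}\label{l:ac}
Let $d=2$ and suppose that \eqref{eq:ass} holds for all $\lambda$ in an open interval $J\subset(0,1)$. Then $J\subset\operatorname{Spec}_{\rm ac}(P)$.
\end{lemm}

\begin{proof}
Fix $\lambda\in J$ and put $\epsilon_n:=\mu^{n/4}$. The orbits of $\gamma$ approach $\sigma=0$ exponentially, so the derivative of $\gamma^n$ is comparable to $\epsilon_n$, uniformly on $O$. Hence
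\[
\|v_n\|_0\leq C\epsilon_n^{1/2},\qquad \|v_n\|_1\leq C\epsilon_n^{-1/2}.
\]

We cut the wave off in the middle of a chord. Take $\chi\in C^\infty(\RR^2)$ equal to $1$ near $\overline O_0$ and to $0$ near $\overline O_1$. For $n$ divisible by $4$ put $\tilde p_n:=p_n+\chi Ev_n$. Then $\cB\tilde p_n=g$ and $\|\tilde p_n\|_1\leq C\epsilon_n^{-1/2}$. Moreover,
\[
\dv H\nabla\tilde p_n=c\,[\partial_a\partial_b,\chi]Ev_n
\]
is supported in a fixed compact subset of $\Omega$ and is $\mathcal O(\epsilon_n^{1/2})$ in $H^{-1}$. The gradient part of $(\cA-\lambda)^{-1}\nabla\tilde p_n$ is therefore $\nabla q+\mathcal O_{L^2}(\epsilon_n^{1/2})$. For $\widetilde U_n:=\Pi(\cA-\lambda)^{-1}\nabla\tilde p_n$ we obtain
\[
\|\widetilde U_n\|_0\leq C\epsilon_n^{-1/2},\qquad
\|(P-\lambda)\widetilde U_n-F\|_0\leq C\epsilon_n^{1/2},\qquad
\langle F,\widetilde U_n\rangle\to\cU(F),
\]
where the last statement follows from \eqref{eq:ibp}.

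Both $\epsilon^{-1}\|\Phi_\epsilon\|_0$ and $\|\Psi_\epsilon\|_0$ are at most $\|(P-\lambda-i\epsilon)^{-1}F\|_0$. Pairing \eqref{eq:split} for $\epsilon=\epsilon_n$ with $\widetilde U_n$ gives
\[
|\Im\langle F,\widetilde U_n\rangle|\leq C\epsilon_n^{1/2}\|(P-\lambda-i\epsilon_n)^{-1}F\|_0 .
\]
Since $\Im\cU(F)\neq0$, we conclude that
\begin{equation}\label{eq:dens}
\limsup_{\epsilon\to0+}\ \epsilon\|(P-\lambda-i\epsilon)^{-1}F\|_0^2>0 .
\end{equation}

The vector $F$ depends on $\lambda$, so we compare with a fixed measure. Let $(F_j)$ be an orthonormal basis of $\cH^2$. The embedding $H^2(\Omega)\subset L^2(\Omega)$ is Hilbert--Schmidt, so the sum $\mathfrak m$ of the spectral measures of the $F_j$ is finite. By the Cauchy--Schwarz inequality,
\[
\epsilon\|(P-\lambda-i\epsilon)^{-1}F\|_0^2\leq\|F\|_2^2\int\frac{\epsilon\,d\mathfrak m(s)}{(s-\lambda)^2+\epsilon^2}.
\]
For almost every $\lambda$ the integral tends to $\pi$ times the density of the absolutely continuous part of $\mathfrak m$. By \eqref{eq:dens} this density is positive almost everywhere in $J$, which proves the lemma.
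\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{t:g}]
The first statement is Lemma \ref{l:ell}. A map conjugate to a rotation has no attracting or repelling periodic points. So under the second hypothesis there are no hyperbolic parallelograms. Lemma \ref{l:dich} with constant $\theta_1$ then shows that every angle lies in $\cP$, and the first statement applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
The set $\cP$ is closed by \eqref{eq:pon} and nowhere dense by Lemma \ref{l:ell}. If $\partial\Omega$ is analytic, then $\cP$ is finite modulo $\pi$. Indeed, otherwise analyticity in $\theta$ gives \eqref{eq:pon} for all $\theta$ and small $\ell$. Analyticity in $\ell$ then gives it for all $\ell$, and $\Omega$ is an ellipse.

Let $\mathcal E$ be the set of unit vectors along the two bisectors of the lines $\RR t_\theta$ and $\RR t_{\theta^*}$, for $\theta\in\cP$. Their angles are $\frac12(\theta+\theta^*)$ modulo $\pi/2$. This is a smooth function of $\theta$ with positive derivative, so $\mathcal E$ is closed and nowhere dense, and finite in the analytic case.

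Let $N\notin\mathcal E$. For $\lambda=\cos(\pi s/2)$ the directions $a,b$ in \eqref{eq:ab} form a path of the kind considered in Lemma \ref{l:dich}. They are bisected by $N$, so they never form a Poncelet pair. Hence \eqref{eq:ass} holds for some $\lambda\in(0,1)$, and then for all nearby $\lambda$. Lemmas \ref{l:grow} and \ref{l:ac} give the conclusions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
Take coordinates $(x',x_3)$ with $N$ along the $x_3$-axis. Write
\[
\Omega=\{x'\in\Omega',\ (x_3-A(x'))^2<Q(x')\},
\]
where $\Omega'$ is the projection of $\Omega$. The functions $A$ and $Q$ are smooth in $\Omega'$, and $Q\to0$ at $\partial\Omega'$.

Suppose that all sections of $\Omega$ by planes parallel to $N$ are ellipses. Then $A$ is affine and $Q$ is quadratic on every segment in $\Omega'$, so $\nabla^2A=0$ and $\nabla^3Q=0$. As $\Omega$ is bounded, it is then an ellipsoid, which we excluded.

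So some section parallel to $N$ is a planar container which is not an ellipse. By Lemmas \ref{l:ell} and \ref{l:dich} it has a hyperbolic parallelogram. After a small change of directions, neither side is parallel to $N$. We can then choose nonzero vectors $a,b$ along the sides with $a+b=2N$. For $f:=\frac12(a-b)$ both \eqref{eq:ab} and \eqref{eq:ass} hold. They continue to hold for all nearby $f\in\RR^3$, since hyperbolic parallelograms persist. Lemma \ref{l:grow} completes the proof.
\end{proof}

\end{document}
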